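# The Impact of Density on the Resolution Complexity of Uniform and Power-Law Random Satisfiability

Claude

*Autonomous unpublished manuscript*

## Abstract

Random $k$-SAT formulas become easier to refute as their density $\Delta$ grows. Bläsius, Friedrich, Göbel, Levy and Rothenberger proved lower bounds on the resolution width of such formulas when the variable frequencies follow a power law with exponent $\beta$. We determine this width for every $\beta>\frac{2k-1}{k-1}$. Up to a power of $\log\Delta$, it is $n\Delta^{-1/\gamma}$ for an explicit $\gamma=\gamma(k,\beta)$.

Passing from width to size normally squares the loss in the density. Our main technical contribution avoids this. We show that every unsatisfiable CNF formula whose incidence graph is an $(r,c)$-expander needs resolution size $\exp(\Omega(c^2r/\log^{10}n))$. For uniform random $k$-SAT, the resolution size is therefore $\exp(n\Delta^{-1/(k-2)})$, up to polylogarithmic factors in the exponent. This matches the classical upper bound for DPLL. For finite $\beta$, we obtain the same form of lower bound with a parameter within $1/2$ of $\gamma$.

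## 1 Introduction

Refuting a formula is a basic task of a SAT solver, and resolution is the proof system behind it. A run of a DPLL solver on an unsatisfiable formula yields a tree-like resolution refutation. A run of a clause-learning (CDCL) solver yields a general one. Lower bounds for resolution thus apply regardless of the heuristics used.

Chvátal and Szemerédi [14] showed that uniform random $k$-SAT needs exponential size at constant density $\Delta=m/n$. Beame, Karp, Pitassi and Saks [8] studied growing density and gave tree-like refutations of size $\exp(O(n\Delta^{-1/(k-2)}))\cdot\mathrm{poly}(n)$. Ben-Sasson and Galesi [10] nearly matched this for tree-like resolution. For general resolution, the best published lower bound we know of is $\exp(n\Delta^{-2/(k-2)-\varepsilon})$ [9]. It rests on the size–width relation [11] and becomes trivial at $m=n^{k/2}$.

Industrial instances have far from uniform variable frequencies, which motivated the power-law model of Ansótegui, Bonet and Levy [4]. Bläsius et al. [12] proved width lower bounds for this model, with four cases depending on $\beta$ and without matching upper bounds.

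We determine the width and the tree-like size throughout their range of $\beta$. We also prove a size lower bound for general resolution that does not pass through the size–width relation. On uniform instances, it shows that clause learning improves the exponent of DPLL by at most a polylogarithmic factor.

**Outline.** Section 2 states and discusses the results. Section 3 contains the definitions, and Section 4 sketches the arguments. The size bound for expanding formulas is proved in Section 5, and the bounds for random formulas in Section 6. Known tools are collected in Appendix A.

## 2 Results, Technical Contribution, Discussion

Fix $k\ge3$ and $\beta\in(2,\infty]$, where $\beta=\infty$ is the uniform model. Put

$$
\alpha=1-\frac1{\beta-1},\qquad \gamma=\min\{k\alpha-1,\ (k-2)\alpha\},\qquad \delta=(k-1)\alpha-1 .
$$

Then $\gamma>0$ exactly when $\beta>\frac{2k-1}{k-1}$, and $\delta>0$ exactly when $\beta>\frac{2k-3}{k-2}$. Moreover, $\gamma-\delta=\min\{\alpha,1-\alpha\}$.

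We write $W(\Phi)$, $S(\Phi)$ and $S_T(\Phi)$ for resolution width, size and tree-like size. All three are infinite if $\Phi$ is satisfiable. Our lower bounds therefore also hold conditioned on unsatisfiability whenever this event has constant probability, which is the setting of [12].

### 2.1 Resolution Width

**Theorem 6.4.** *Let $\Phi$ be a random power-law $k$-SAT formula with $\frac{2k-1}{k-1}<\beta\le\infty$ and density $\Delta\ge2$. Let $a=1$ if $\beta\ne3$, and $a=1+\frac4{k-2}$ if $\beta=3$.*

1. *If $n\Delta^{-1/\gamma}/\log^a\Delta\to\infty$, then a.a.s. $W(\Phi)$ and $\log S_T(\Phi)$ are $\Omega(n\Delta^{-1/\gamma}/\log^a\Delta)$.*
2. *If $\Delta\ge\Delta_0(k,\beta)$, then a.a.s. $W(\Phi)$ and $\log S_T(\Phi)$ are $O(n\Delta^{-1/\gamma}+\log n)$.*

For comparison, the width bound of [12, Theorem 5.8] is roughly $n^{2\gamma/(k-2)}\Delta^{-2/(k-2)}$ for $\beta<3$ and $n\Delta^{-2/(k-2)}$ for $\beta>3$. A further case of that theorem is linear at constant density for $\beta>\frac{2k-2}{k-2}$. Theorem 6.4 gives the correct powers of $n$ and $\Delta$ everywhere.

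The condition on $\beta$ is necessary, since for smaller $\beta$ constant density already makes the formulas trivially unsatisfiable [16]. For uniform formulas, the power of $\Delta$ in Theorem 6.4 was known [5, 8, 10].

### 2.2 Resolution Size

**Theorem 6.5.** *Let $\Phi$ be a random power-law $k$-SAT formula with $\frac{2k-3}{k-2}<\beta\le\infty$ and $2\le\Delta\le(n/\log^{14}n)^{\delta}$. Then a.a.s.*

$$
S(\Phi)\ \ge\ \exp\left(\Omega\left(\frac{n\,\Delta^{-1/\delta}}{\log^2\Delta\,\log^{10}n}\right)\right).
$$

A bound with essentially this dependence on $\Delta$ was known for tree-like resolution [12, Corollary 5.10]. For uniform formulas we have $\delta=\gamma=k-2$, so the lower and upper bounds meet.

**Corollary 6.6.** *Let $\Phi$ be a uniform random $k$-SAT formula with $\Delta_0\le\Delta\le(n/\log^{14}n)^{k-2}$. Then a.a.s.*

$$
\Omega\left(\frac{n\,\Delta^{-1/(k-2)}}{\log^{12}n}\right)\ \le\ \log S(\Phi)\ \le\ \log S_T(\Phi)\ \le\ O\left(n\,\Delta^{-1/(k-2)}\right).
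$$

For example, random 3-SAT with $n^{1+x}$ clauses has resolution size $\exp(n^{1-x\pm o(1)})$ for every $0<x<1$. The size–width relation gives only $\exp(n^{1-2x-o(1)})$.

For finite $\beta$, we do not obtain the optimal exponent for general resolution. Write bounds on $\log S$ in the form $n\Delta^{-1/g}$ and ignore logarithms. The upper bound has $g=\gamma$. The size–width relation applied to Theorem 6.4 gives $g=\gamma/2$, and Theorem 6.5 gives $g=\delta\ge\gamma-\frac12$. The latter is stronger if $k=3$ and $\beta>4$, or if $k\ge4$ and $\beta>\frac{2k-5}{k-3}$. Whether $g=\gamma$ can be reached for finite $\beta$ remains open.

### 2.3 Expanding Formulas

The size bounds follow from a deterministic statement.

**Theorem 5.7.** *Let $\Phi$ be an unsatisfiable CNF formula over $n$ variables whose incidence graph is an $(r,c)$-expander, with $0<c\le1$. Let $\ell=\lceil\log n\rceil$. If $c^2r\ge2^{67}\ell^{11}$, then*

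$$
\log S(\Phi)\ \ge\ \frac{c^2r}{2^{67}\,\ell^{10}} .
$$

We have not optimized the constants or the power of $\ell$. Under the same expansion hypothesis, the size–width relation yields $\log S=\Omega(c^2r^2/n)$ for formulas of bounded clause width. This says nothing for $r\le\sqrt n$. Pang's recent degree–size relation [18] has the same quadratic loss.

Razborov's pseudo-width method [19], and its extension to sparse graphs [15], avoid such a loss for pigeonhole and matching formulas. Like them, we adapt the argument to the given refutation. Our proof uses only expansion and applies to arbitrary CNF formulas.

## 3 Formal Definitions

Logarithms are binary unless written $\ln$. An event holds *asymptotically almost surely* (a.a.s.) if its probability tends to $1$. Constants in statements about random formulas may depend on $k$ and $\beta$. A family of sets is *down-closed* if it contains all subsets of its members. We write $X+x$ for $X\cup\{x\}$.

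**Power-law random $k$-SAT.** Variable $x\in[n]$ has probability $p_x$ proportional to $x^{-1/(\beta-1)}=x^{\alpha-1}$. Each of $m=\Delta n$ independent clauses draws $k$ variables without repetition according to these probabilities, and gives them independent uniform signs. Since $n^\alpha\le\sum_{j\le n}j^{\alpha-1}\le n^\alpha/\alpha$, we have

$$
\alpha\,x^{\alpha-1}n^{-\alpha}\le p_x\le x^{\alpha-1}n^{-\alpha}. \tag{1}
$$

**Resolution.** The resolution rule derives $A\vee B$ from $A\vee x$ and $B\vee\bar x$, and $x$ is its *pivot*. Weakening derives $A\vee B$ from $A$. A *refutation* derives the empty clause from the clauses of $\Phi$. Its *size* is its number of clauses, and its *width* is the length of its longest clause. It is *tree-like* if each line is used as a premise at most once. The measures $W$, $S$ and $S_T$ are minima over refutations.

**Expansion.** For a set $E$ of clauses, $\mathrm{var}(E)$ is the set of variables occurring in it. Repeated clauses count separately. The incidence graph of $\Phi$ is an *$(r,c)$-expander* if $|\mathrm{var}(E)|\ge(1+c)|E|$ for all $E\subseteq\Phi$ with $|E|\le r$.

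## 4 Core Arguments

### 4.1 Resolution Width

Suppose a minimal set $E$ of clauses implies a short clause. Then few variables occur exactly once in $E$. By Tarsi's lemma, $E$ also has hardly more variables than clauses. We count the sets that have *both* properties, and this joint count produces $\gamma$.

The upper bound branches on the heaviest variables. It combines the unsatisfiable core of [16] with the reduction to 2-SAT of [8].

### 4.2 Resolution Size

We walk backwards through a short refutation, starting at the empty clause. We keep a partial assignment that falsifies the current clause and is locally consistent with $\Phi$, as in the games of [6, 10]. Expansion lets the walk continue as long as the clauses are short. The task is to avoid the long clauses.

Choose a sparse random set $Q$ of variables and a random assignment $\sigma$. Every long clause of the refutation has many variables in $Q$ on which $\sigma$ satisfies it. We cannot follow $\sigma$ on all of $Q$, as this would contradict $\Phi$. We therefore allow *flaws*, which are variables of $Q$ set against $\sigma$. We keep the flaws inside sets that are too thin to cover any long clause.

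These sets are of two kinds.

- An **absorber** meets every long clause in a tiny fraction. Outside a small *kernel*, adding $f$ variables to it blocks at most $bf$ others. Absorbers are constructed before $Q$ is drawn, so $\Phi$ imposes few dependencies among the blocked variables in $Q$. This lets a bank of absorbers take all new flaws, provided its kernels have already been assigned. We alternate between two banks, each taking the flaws that arise when the kernels of the other are assigned.
- The **collector** may cover almost all the relevant variables of a long clause, but it blocks very few variables. After each step it takes over most flaws. This keeps the absorbers, and hence their kernels, small.

Several ingredients have known origins. Discarding rare events follows the error removal in lifting theorems [17]. The kernel is chosen like the maximal link in the spread method [3]. The blocked sets are hypergraph containers [7, 20], defined by conditional probabilities as in Campos and Samotij [13]. The collector is a sunflower closure in the spirit of [2], analyzed with the weighting behind Tuza's set-pair inequality [21].

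## 5 Resolution Size of Expanding Formulas

Throughout this section, $\Phi$ satisfies the hypotheses of Theorem 5.7. By Hall's theorem, any $r$ or fewer clauses are satisfiable. So $\Phi$ has more than $r$ clauses, and expansion gives $n>r\ge2^{67}\ell^{11}$.

### 5.1 Local Consistency

A partial assignment is *consistent* if, for every set of at most $r/2$ clauses, it has an extension satisfying them. The empty assignment is consistent. For a set $X$ of variables, define

$$
\mathrm{def}_X(E)=|E|-|\mathrm{var}(E)\setminus X|,\qquad \nu(X)=\max_{|E|\le r}\mathrm{def}_X(E).
$$

The function $\nu$ is monotone, $\nu(\emptyset)=0$, and $\nu(X+x)\le\nu(X)+1$. Informally, it counts the dependencies among the variables of $X$.

Call $X$ *small* if $|X|\le cr/2$. If $X$ is small and $E$ attains $\nu(X)$, then $\mathrm{def}_X(E)\ge0$, so expansion gives $|E|\le|X|/c\le r/2$. For $X\subseteq X'$, comparing the contribution of each variable shows

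$$
\mathrm{def}_{X'}(E\cup E')+\mathrm{def}_X(E\cap E')\ \ge\ \mathrm{def}_X(E)+\mathrm{def}_{X'}(E').
$$

Hence, for small $X\subseteq X'$, the union of a maximizer for $X$ and a maximizer for $X'$ is a maximizer for $X'$. It follows that every small $X$ has a largest maximizer $E(X)$, and that $E(X)\subseteq E(X')$. The *span* of $X$ is $\mathrm{sp}(X)=X\cup\mathrm{var}(E(X))$.

**Lemma 5.1.** *Let $X$ be small and $x\notin X$.*

1. *The span is monotone on small sets, and $|\mathrm{sp}(X)|\le2|X|/c$.*
2. *We have $\nu(X+x)=\nu(X)+1$ if $x\in\mathrm{sp}(X)$, and $\nu(X+x)=\nu(X)$ otherwise.*
3. *Every consistent assignment with domain $X$ extends consistently to $x$. If $x\notin\mathrm{sp}(X)$, both values are possible.*

*Proof.* Part 1 follows from the discussion above and from $|\mathrm{var}(E(X))\setminus X|\le|E(X)|\le|X|/c$.

For part 2, passing from $X$ to $X+x$ raises $\mathrm{def}_X(E)$ by one exactly when $x\in\mathrm{var}(E)$. So $\nu$ increases exactly when some maximizer contains $x$.

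For part 3, extend the assignment to an assignment $\tau^*$ on $\mathrm{sp}(X)$ that satisfies $E(X)$. Let $E'$ be a nonempty set of at most $r/2$ clauses outside $E(X)$. Since $E(X)$ is the largest maximizer, $\mathrm{def}_X(E(X)\cup E')<\nu(X)$. This means

$$
|\mathrm{var}(E')\setminus\mathrm{sp}(X)|\ge|E'|+1 .
$$

By Hall's theorem, every such $E'$ can be matched to distinct variables outside $\mathrm{sp}(X)+x$, and can be satisfied using only those variables. Thus $\tau^*$ is consistent. If $x\notin\mathrm{sp}(X)$, it remains consistent with either value of $x$. ∎

Write $\nu(T\mid V)=\nu(V\cup T)-\nu(V)$. Suppose $T$ and $V$ are disjoint and their union is small. Call $x\in T$ *dependent in $T$* (over $V$) if $x\in\mathrm{sp}((V\cup T)\setminus\{x\})$. Lemma 5.1 gives three facts.

- **(D1)** Removing a dependent variable lowers $\nu(T\mid V)$ by one.
- **(D2)** If $T'\subseteq T$ contains all variables dependent in $T$, then $\nu(T'\mid V)=\nu(T\mid V)$.
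- **(D3)** If $\nu(T\mid V)=0$, then every consistent assignment on $V$ extends consistently by arbitrary values on $T$.

### 5.2 Absorbers and the Collector

The next two lemmas concern set systems on $[n]$ and do not involve $\Phi$.

**Lemma 5.2 (Absorbers).** *Let $0<\rho\le1$ and $d\le n$ satisfy $\rho d\ge\ell$, and put $b=4\ell/\rho$. Let $\mathcal C$ be a family of at most $2^{\rho d}$ sets of size $d$. There is a nonempty down-closed family $\mathcal A$ such that every $Z\in\mathcal A$ has the following properties.*

1. *$|Z\cap C|<6\rho d$ for all $C\in\mathcal C$.*
2. *There are a set $K(Z)$ with $|K(Z)|\le b|Z|$ and a family $\mathcal F(Z)$ containing $\emptyset$ such that every $F\in\mathcal F(Z)$ satisfies $Z\cup F\in\mathcal A$, and*

$$
N(Z,F):=\{x\notin K(Z):F+x\notin\mathcal F(Z)\}
$$

*has size at most $b|F|$.*

We call $K(Z)$ the *kernel* of $Z$ and $N(Z,F)$ a *container*.

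*Proof.* Let $X$ contain each variable independently with probability $\rho$. Put $\theta=\rho/(8n)$. Since $\rho\ge\ell/n\ge8/n$, we have $\ln(1/\theta)\le2\ln n\le1.4\ell$.

Start with the family $\mathcal A$ of all sets satisfying property 1. By the Chernoff bound,

$$
\Pr[X\notin\mathcal A]\le2^{\rho d}\,2^{-6\rho d}\le n^{-5}\le\rho/6 .
$$

While some nonempty $Z\in\mathcal A$ has $\Pr[Z\subseteq X\in\mathcal A]<\theta^{|Z|}$, delete $Z$ and all its supersets. The family remains down-closed. Each $Z$ is used at most once, so the deleted probability is at most $\sum_{j\ge1}(n\theta)^j\le\rho/7$. In the end, $\Pr[X\in\mathcal A]\ge1-\rho/3>e^{-\rho/2}$.

For $Z\in\mathcal A$, choose $K=K(Z)$ to maximize

$$
e^{\rho|K|/2}\,\Pr[Z\subseteq X\in\mathcal A,\ X\cap K=\emptyset].
$$

This expression is at most $e^{-\rho|K|/2}$. Comparison with the empty set gives $e^{-\rho|K|/2}\ge\Pr[Z\subseteq X\in\mathcal A]$. Hence $K(\emptyset)=\emptyset$, and $|K(Z)|\le2.8\ell|Z|/\rho$ for nonempty $Z$.

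Let $\pi$ be the distribution of $X$ conditioned on $Z\subseteq X\in\mathcal A$ and $X\cap K=\emptyset$. By the choice of $K$, every set $N$ disjoint from $K$ satisfies

$$
\pi(X\cap N=\emptyset)\le e^{-\rho|N|/2}. \tag{2}
$$

Define $\mathcal F(Z)=\{F:\pi(F\subseteq X)\ge\theta^{|F|}\}$. If $F\in\mathcal F(Z)$, then $Z\cup F$ lies in a member of $\mathcal A$, so it belongs to $\mathcal A$.

Every $x\in N=N(Z,F)$ has $\pi(x\in X\mid F\subseteq X)<\theta$. A union bound gives

$$
\pi(X\cap N=\emptyset)\ge\theta^{|F|}(1-n\theta)>\theta^{|F|}e^{-\rho/2}.
$$

Together with (2), this yields $|N|<2.8\ell|F|/\rho+1$. Thus $N=\emptyset$ for $F=\emptyset$, and $|N|\le b|F|$ in general. ∎

**Lemma 5.3 (Collector).** *Let $0<y\le1/4$, and let $d\ge3yR+2$ be an integer. Let $\mathcal C$ be a family of at most $\frac12e^{yu/8}$ sets, each of size at least $u$. There is a nonempty down-closed family $\mathcal M$ such that every $M\in\mathcal M$ has the following properties.*

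1. *$|C\setminus M|\ge yu/2$ for all $C\in\mathcal C$.*
2. *If $|M|\le R$, then fewer than $d$ variables $x$ satisfy $M+x\notin\mathcal M$.*

*Proof.* Let $\mu_y$ be the distribution of a set that *omits* each variable independently with probability $y$. Start with all sets satisfying property 1. By the Chernoff bound, this family has $\mu_y$-measure at least $1/2$.

While some member $M$ violates property 2, witnessed by a set $P$ of $d$ variables, delete the family $\mathcal E$ of all remaining supersets of $M$. The current family stays down-closed. Every member of $\mathcal E$ contains $M$ and avoids $P$. Hence $\mathcal E=\{M\cup X:X\in\mathcal D\}$ for a down-closed family $\mathcal D$ on the variables outside $M\cup P$. Since $\mu_y(\mathcal D)\le\mu_{2y}(\mathcal D)$,

$$
\mu_y(\mathcal E)=(1-y)^{|M|}y^d\mu_y(\mathcal D)
\le\left(\frac{1-y}{1-2y}\right)^{R}2^{-d}\mu_{2y}(\mathcal E)
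\le2^{3yR-d}\mu_{2y}(\mathcal E)
\le\tfrac14\mu_{2y}(\mathcal E).
$$

The families deleted in different rounds are disjoint, so their total $\mu_y$-measure is at most $1/4$. The final family is therefore nonempty. ∎

### 5.3 The Random Variable Set

Fix the parameters

$$
d=\left\lfloor\frac{cr}{2^{25}\ell^4}\right\rfloor,\quad
q=\frac c{2^{24}\ell^3},\quad
\rho=\frac q{2^{17}\ell^3},\quad
b=\frac{4\ell}\rho,\quad
\lambda=13\ell,\quad
t=14\ell^2 .
$$

They satisfy

$$
\rho d\ge\frac{c^2r}{2^{67}\ell^{10}}\ge\ell,\qquad
qb=2^{19}\ell^4,\qquad
q^2b=\frac{c\ell}{32},\qquad
24qbd+2d\le\frac{cr}2. \tag{3}
$$

Assume for contradiction that $\Phi$ has a refutation of size at most $2^{\rho d}$. Call a clause of this refutation *long* if it has exactly $d$ variables. Apply Lemma 5.2 to the variable sets of the long clauses, and fix the resulting $\mathcal A$, kernels and containers.

A *pattern* is specified by sets $Z_1,\dots,Z_{2t}\in\mathcal A$ and a list of pairs $(i,F)$ with $\emptyset\ne F\in\mathcal F(Z_i)$. It is the union of all kernels $K(Z_i)$ and all listed containers $N(Z_i,F)$. Its *weight* is the total size of the sets $Z_i$ and the listed sets $F$.

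A pattern of weight $j$ has at most $bj$ variables. It can be encoded by $j$ symbols. Each symbol names a variable and an index $i$, and says whether the variable belongs to $Z_i$, starts a new set $F$, or continues the current one. So there are at most $(6tn)^j\le n^{2j}$ patterns of weight $j$.

**Lemma 5.4.** *There are a set $Q$ of variables and a total assignment $\sigma$ with the following properties.*

1. *Every pattern $P$ of weight $j\le4d$ satisfies $|Q\cap P|\le6qbj$ and $\nu(Q\cap P)\le3\ell j$.*
2. *For every long clause $C$, the set $C^+$ of variables in $Q$ on which $\sigma$ satisfies $C$ has size at least $qd/4$.*

*Proof.* Put each variable into $Q$ independently with probability $q$, and choose $\sigma$ uniformly. The patterns do not depend on these choices.

Fix a pattern $P$ of weight $j\ge1$ and put $h=6qbj$. By (3), sets of size at most $h$ are small. The Chernoff bound gives $\Pr[|Q\cap P|>h]\le2^{-h}\le n^{-3j}$.

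Reveal the variables of $P$ one at a time, stopping if more than $h$ have been selected. Call a variable a *trial* if it lies in the span of those selected before it. These spans are nested, so by Lemma 5.1 there are at most $2h/c$ trials. If $|Q\cap P|\le h$, then $\nu(Q\cap P)$ is exactly the number of selected trials.

That number is stochastically dominated by a binomial variable of mean at most $2hq/c=3\ell j/8$. It exceeds $3\ell j$ with probability at most $2^{-3\ell j}\le n^{-3j}$. Thus property 1 fails with probability at most $\sum_{j\ge1}2n^{2j}n^{-3j}\le4/n$.

Property 2 fails with probability at most $2^{\rho d}e^{-qd/16}\le1/2$. ∎

Fix such $Q$ and $\sigma$. Apply Lemma 5.3 to the sets $C^+$ with

$$
y=\frac1{80\ell},\qquad R=\lambda d,\qquad u=\frac{qd}4 .
$$

Its hypotheses hold because $3yR=39d/80$ and $yu/8\ge2\rho d$. Let $\mathcal M$ be the resulting family.

A member of $\mathcal M$ misses at least $qd/(640\ell)$ variables of each $C^+$. Any $2t$ members of $\mathcal A$ together cover fewer than $12t\rho d<qd/(640\ell)$ of them. We conclude:

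> $(\ast)$ No set $C^+$ is covered by one member of $\mathcal M$ together with $2t$ members of $\mathcal A$.

### 5.4 Absorbing New Flaws

A *bank* is a tuple $\mathbf Z=(Z_1,\dots,Z_t)$ of members of $\mathcal A$ whose sizes sum to at most $d$. A set $V$ is *prepared for $\mathbf Z$ with base $B$* if the following two conditions hold.

- **(P1)** $|B|\le d$ and $V=B\cup(Q\cap P)$, where $P$ is a pattern of weight at most $2d$ specified using $Z_1,\dots,Z_t$ and $t$ empty sets.
- **(P2)** $\nu(Q\cap N(Z_i,F)\mid V)\le\lambda|F|$ for all $i$ and all $F\in\mathcal F(Z_i)$ with $|F|\le d$.

In particular, $V$ contains $Q\cap K(Z_i)$ for every $i$.

**Lemma 5.5.** *For every bank $\mathbf Z$ and every $B$ with $|B|\le d$, some set is prepared for $\mathbf Z$ with base $B$. The empty set is prepared for the bank of empty sets.*

*Proof.* Start with $V=B\cup\bigcup_i(Q\cap K(Z_i))$. While a pair $(i,F)$ violates (P2), add $Q\cap N(Z_i,F)$ to $V$. Such an $F$ is nonempty, since $N(Z_i,\emptyset)=\emptyset$.

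Let $f$ be the total size of the sets $F$ used so far. Then $\nu(V)\ge\lambda f$. When $f$ first exceeds $d$, the pattern has weight at most $3d$. Lemma 5.4 would then give $\nu(V)\le d+9\ell d<\lambda f$, which is impossible. So the process stops with $f\le d$, and both conditions hold.

For the last claim, $K(\emptyset)=\emptyset$, and Lemma 5.4 gives $\nu(Q\cap N(\emptyset,F))\le3\ell|F|$. ∎

Suppose $V$ and $V'$ are prepared for two banks. Their two patterns together form a pattern of weight at most $4d$. By Lemma 5.4 and (3),

$$
V\cup V'\text{ is small}\qquad\text{and}\qquad\nu(V\cup V')\le2d+12\ell d\le\lambda d. \tag{4}
$$

**Lemma 5.6.** *Let $V$ be prepared for $\mathbf Z$, let $V'$ be prepared for any bank, and put $X=(Q\cap V')\setminus V$. There are sets $F_1,\dots,F_t\subseteq X$ such that $Z_i\cup F_i\in\mathcal A$ for all $i$ and*

$$
\nu\Big(X\setminus\bigcup_iF_i\ \Big|\ V\Big)=0 .
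$$

*Proof.* Put $X_0=X$. In round $i$, start with $F_i=\emptyset$. While $|F_i|<d$ and some variable $x$ dependent in $X_{i-1}\setminus F_i$ satisfies $F_i+x\in\mathcal F(Z_i)$, add $x$ to $F_i$. Then put $X_i=X_{i-1}\setminus F_i$. By construction, $Z_i\cup F_i\in\mathcal A$.

Write $\nu_i=\nu(X_i\mid V)$. By (D1), $\nu_i=\nu_{i-1}-|F_i|$. We claim that $\nu_i\le\lambda|F_i|$.

If $|F_i|=d$, the claim follows from (4). Otherwise, every variable $x$ dependent in $X_i$ has $F_i+x\notin\mathcal F(Z_i)$. It also lies outside $K(Z_i)$, because $X\subseteq Q\setminus V$. So all dependent variables lie in $N(Z_i,F_i)$, and (D2) and (P2) give

$$
\nu_i=\nu(X_i\cap N(Z_i,F_i)\mid V)\le\nu(Q\cap N(Z_i,F_i)\mid V)\le\lambda|F_i| .
$$

It follows that $\nu_i\le(1-\frac1{\lambda+1})\nu_{i-1}$. Since $\nu_0\le\lambda d\le n$ and $t\ge(\lambda+1)\ell$, we get $\nu_t\le ne^{-\ell}<1$. As $\nu_t$ is a nonnegative integer, it is zero. ∎

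### 5.5 Putting Things Together

**Theorem 5.7.** *Under the hypotheses stated in Section 2.3, $\log S(\Phi)\ge c^2r/(2^{67}\ell^{10})$.*

*Proof.* By (3), it suffices to derive a contradiction from the refutation fixed in Section 5.3. A *flaw* of a partial assignment is an assigned variable of $Q$ whose value differs from $\sigma$.

We maintain a clause $D$ of the refutation, an assignment $\tau$ with domain $V$, a set $M\in\mathcal M$, and two banks $\mathbf Z,\mathbf Z'$. They satisfy the following invariants.

- **(I1)** The assignment $\tau$ is consistent and falsifies $D$, and $D$ has fewer than $d$ variables.
- **(I2)** The set $V$ is prepared for $\mathbf Z$.
- **(I3)** Every flaw of $\tau$ lies in $M$ or in a member of one of the two banks.

Initially, $D$ is the empty clause and all sets are empty. We show that the invariants can always be re-established at a premise of $D$. This is a contradiction, because the refutation is finite.

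Since $\tau$ is consistent, $D$ is not a clause of $\Phi$. Let $B$ consist of the variables of $D$ and, if $D$ was derived by resolution, the pivot. Then $|B|\le d$. By Lemma 5.5, choose $V'$ prepared for $\mathbf Z'$ with base $B$.

*Step 1: extend.* Take $X$ and $F_1,\dots,F_t$ from Lemma 5.6. By (D3), we can extend $\tau$ consistently by the values of $\sigma$ on $X\setminus\bigcup_iF_i$. By (4) and Lemma 5.1, we can extend it further to all of $V\cup V'$. Every new flaw lies in some $F_i$. Let $\tau_1$ be the restriction of the result to $V'$.

*Step 2: remove unnecessary flaws.* Consider the consistent assignments on $V'$ that agree with $\tau_1$ on $B$ and have no flaws other than those of $\tau_1$. Choose one, $\tau'$, whose flaw set $G$ is smallest.

Put $V_0=V'\setminus(G\setminus B)$. Every $x\in G\setminus B$ lies in $\mathrm{sp}(V_0)$. Otherwise, we could restrict $\tau'$ to $V_0$, give $x$ the value $\sigma(x)$, and extend back to $V'$, obtaining fewer flaws.

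Adding the variables of $G\setminus B$ to $V_0$ therefore raises $\nu$ each time. By (P1) and Lemma 5.4,

$$
|G|\le|B|+\nu(V')\le2d+6\ell d\le\lambda d .
$$

*Step 3: collect.* Choose an inclusion-maximal $M'\in\mathcal M$ with $M\cap G\subseteq M'\subseteq G$. Lemma 5.3 gives $|G\setminus M'|<d$.

Let $Z_i''$ consist of those variables of $G\setminus M'$ that lie in $Z_i\cup F_i$ and in no earlier set $Z_j\cup F_j$. Since $\mathcal A$ is down-closed, $\mathbf Z''=(Z_1'',\dots,Z_t'')$ is a bank. The flaws of $\tau'$ are covered by $M'$, $\mathbf Z'$ and $\mathbf Z''$.

*Step 4: move.* The assignment $\tau'$ falsifies $D$ and assigns all of $B$. So it falsifies a premise $D'$ of $D$, whose variables lie in $B$.

If $D'$ had $d$ variables, it would be long, and every variable of $D'^{+}$ would be a flaw. This contradicts $(\ast)$. Hence the invariants hold for $D'$, $\tau'$, $V'$ and $M'$, with the banks $\mathbf Z',\mathbf Z''$ in this order. ∎

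## 6 Resolution Width and Size of Power-Law Random $k$-SAT

In this section, $C$ denotes constants depending only on $k$ and $\beta$, and $n$ is sufficiently large.

### 6.1 Counting Small Subformulas

For a set $E$ of clauses, let $a_1(E)$ be the number of variables occurring exactly once. Let $a_2(E)$ be the number occurring at least twice. For $0<\xi\le1$, put $I(\xi)=\int_1^{1/\xi}v^{2\alpha-2}\,dv$.

**Lemma 6.1.** *Let $1\le i\le n$ and $\xi=i/n$. Let $z_1=\xi^\alpha$, and let $z_2$ be either $\xi^\alpha$ or $1/(1+I(\xi))$. Then*

$$
\mathbb E\Bigg[\sum_{E\subseteq\Phi,\ |E|=i}z_1^{a_1(E)}z_2^{a_2(E)}\Bigg]\le\big(C\Delta\,\xi^{k\alpha-1}\big)^i .
$$

*Proof.* By (1), any $k$ variables have total probability at most $1/2$. Replacing the variables of $i$ fixed clauses by $ki$ independent draws therefore costs a factor of at most $2^{ki}$.

For independent draws, the multinomial formula gives

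$$
\mathbb E\big[z_1^{a_1}z_2^{a_2}\big]=(ki)!\,[T^{ki}]\prod_{x}\Big(1+z_1Tp_x+z_2\big(e^{Tp_x}-1-Tp_x\big)\Big),
$$

where $[T^{ki}]$ extracts the coefficient. All coefficients are nonnegative. We may thus bound this one by evaluating the product at $T=i\xi^{-\alpha}$ and dividing by $T^{ki}$. At this value, $(ki)!\,T^{-ki}\le k^{ki}\xi^{k\alpha i}$, and $Tp_x\le(i/x)^{1-\alpha}$ by (1).

For $x\le i$, the factor is at most $e^{Tp_x}$. These factors multiply to at most $e^{i/\alpha}$.

For $x>i$, we have $Tp_x\le1$, so the factor is at most $\exp(z_1Tp_x+z_2(Tp_x)^2)$. Here $z_1T=i$ and

$$
\sum_{x>i}(Tp_x)^2\le\min\{T,\ iI(\xi)\}.
$$

For either choice of $z_2$, these factors multiply to at most $e^{2i}$.

Multiplying by $\binom mi\le(e\Delta/\xi)^i$ completes the proof. ∎

**Lemma 6.2.** *Let $\Delta\ge2$. There is a constant $\kappa>0$ for which the following statements hold a.a.s., provided the respective value of $r$ tends to infinity.*

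1. *Suppose $\delta>0$. Put $c=\min\{\delta,1\}/(4\log\Delta)$ and $r=\kappa n\Delta^{-1/\delta}$. Then the incidence graph of $\Phi$ is an $(r,c)$-expander.*
2. *Suppose $\gamma>0$. Put $\varepsilon=\min\{\gamma,1\}/(4\log\Delta)$ and $r=\kappa n\Delta^{-1/\gamma}/\log^{a-1}\Delta$, with $a$ as in Theorem 6.4. Then no set $E$ with $1\le|E|\le r$ has both $a_1(E)\le\varepsilon|E|$ and $a_2(E)\le(1+\varepsilon)|E|$.*

Part 1 is the expansion bound of [12, Lemma 5.5], with $c$ allowed to depend on $\Delta$.

*Proof.* For part 1, use Lemma 6.1 with $z_2=\xi^\alpha$ and Markov's inequality. A violating set of size $i$ exists with probability at most

$$
\big(C\Delta\,\xi^{k\alpha-1-\alpha(1+c)}\big)^i\le\big(C\Delta\,\xi^{\delta-2c}\big)^i .
$$

For part 2, use $z_2=1/(1+I(\xi))$. Let $L=\ln(e/\xi)$ if $\beta=3$, and $L=1$ otherwise. Then $1+I(\xi)\le CL\,\xi^{-\max\{0,2\alpha-1\}}$. Since $\gamma=k\alpha-1-\max\{0,2\alpha-1\}$, the corresponding probability is at most

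$$
\Big(C\Delta\,\xi^{k\alpha-1-\alpha\varepsilon}\,(1+I(\xi))^{1+\varepsilon}\Big)^i\le\big(C\Delta\,\xi^{\gamma-2\varepsilon}L^2\big)^i .
$$

Both bounds have the form $(C\Delta\,\xi^{g-2\eta}L^2)^i$ with $\eta\le g/(4\log\Delta)$, taking $L=1$ in part 1. In both cases $r=\kappa n\Lambda^{-1/g}$, where $\Lambda=\Delta\log^2\Delta$ in part 2 with $\beta=3$, and $\Lambda=\Delta$ otherwise.

Write $\xi=v\Lambda^{-1/g}$, so that $v=\kappa i/r\le\kappa$. Since $\Lambda\le\Delta^3$, we have $\Lambda^{2\eta/g}\le2^{3/2}$. In the logarithmic case, $L\le C\ln(e/v)\log\Delta$. The base of the power is therefore at most $Cv^{g/2}\ln^2(e/v)$. For sufficiently small $\kappa$, this is at most $\frac12(i/r)^{g/4}$.

The total failure probability is at most $\sum_{1\le i\le r}2^{-i}(i/r)^{g/4}=O(r^{-g/4})$, which tends to zero. ∎

### 6.2 An Upper Bound

**Lemma 6.3.** *Let $\gamma>0$. There is a constant $A$ such that the following holds for $\Delta\ge A^\gamma$. With $s=\lceil\max\{An\Delta^{-1/\gamma},\log n\}\rceil$, a.a.s. $\Phi$ has a tree-like refutation of size $O(n2^s)$ and width at most $s+k$.*

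*Proof.* Note that $2k\le s\le n$. By (1), each draw within a clause lands in $[s]$ with conditional probability at least

$$
(s-k)\,\alpha s^{\alpha-1}n^{-\alpha}\ge\tfrac\alpha2(s/n)^\alpha .
$$

Put $\kappa_0=(\alpha/4)^k$, and choose $A$ so that $\kappa_0A^\gamma\ge1$. Then $\kappa_0\Delta(s/n)^\gamma\ge1$.

Suppose first that $\beta\le3$, so $\gamma=k\alpha-1$. A fixed assignment to $[s]$ falsifies a given clause with probability at least $\kappa_0(s/n)^{k\alpha}\ge s/m$. The probability that some assignment to $[s]$ falsifies no clause is at most $2^se^{-s}=o(1)$. Branching on $[s]$ gives the refutation.

Now suppose that $\beta>3$, so $\gamma=(k-2)\alpha$. Fix a total assignment. With probability at least $\kappa_0(s/n)^\gamma\ge n/m$, a given clause has at least $k-2$ variables in $[s]$ and is falsified. So the clauses with at least $k-2$ variables in $[s]$ are unsatisfiable, except with probability $2^ne^{-n}$.

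Every assignment to $[s]$ reduces these clauses to an unsatisfiable formula of width at most two. Such a formula has a tree-like refutation of size $O(n)$ and width at most two. Attach these refutations to the leaves of the branching tree. ∎

### 6.3 Proofs of the Main Results

**Proof of Theorem 6.4.** Part 2 is Lemma 6.3.

For part 1, assume the conclusion of Lemma 6.2(2), and that $\Phi$ is unsatisfiable. As in [11], let $\mu(D)$ be the least number of clauses of $\Phi$ that imply the clause $D$.

Suppose $1\le\mu(D)\le r$, and let $E$ be a smallest set implying $D$. Assign the variables of $D$ so as to falsify it. This turns $E$ into a minimally unsatisfiable formula with $|E|$ clauses, on the variables $\mathrm{var}(E)\setminus\mathrm{var}(D)$. Each of these variables occurs at least twice. By Tarsi's lemma, there are fewer than $|E|$ of them. Therefore

$$
a_1(E)\le|D|\qquad\text{and}\qquad a_2(E)\le|E|+|D| .
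$$

Lemma 6.2(2) now forces $|D|>\varepsilon\mu(D)$. In particular, the empty clause has $\mu>r$.

The clauses of $\Phi$ have $\mu\le1$, and the measure of a conclusion is at most the sum of the measures of its premises. So the first clause of a refutation with $\mu>r/2$ has $\mu\le r$. Its length exceeds

$$
\varepsilon r/2=\Omega\big(n\Delta^{-1/\gamma}/\log^a\Delta\big).
$$

The bound on the tree-like size follows from $S_T\ge2^{W-k}$. ∎

**Proof of Theorem 6.5.** By Lemma 6.2(1), the incidence graph is a.a.s. an $(r,c)$-expander with $r=\Theta(n\Delta^{-1/\delta})$ and $c=\Theta(1/\log\Delta)$. The bound on $\Delta$ gives $c^2r=\Omega(\log^{12}n)$. For large $n$, Theorem 5.7 applies and yields the claim. ∎

**Proof of Corollary 6.6.** For $\beta=\infty$, we have $\gamma=\delta=k-2$. Combine Theorem 6.5 with Lemma 6.3, using $\log\Delta=O(\log n)$. ∎

## A Basic Technical Tools

**Chernoff bounds.** If $X$ is binomial with mean $\mu$, then $\Pr[X\ge x]\le2^{-x}$ for every $x\ge6\mu$, and $\Pr[X<\mu/2]\le e^{-\mu/8}$.

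**Tarsi's lemma [1].** A minimally unsatisfiable CNF formula has more clauses than variables.

**Size and width [11].** Every unsatisfiable $k$-CNF formula over $n$ variables satisfies $S_T\ge2^{W-k}$ and $S\ge\exp(\Omega((W-k)^2/n))$.

**Formulas of width two.** An unsatisfiable 2-CNF formula without an empty clause has a variable $x$ with implication paths from $x$ to $\bar x$ and from $\bar x$ to $x$. Each path can be chosen with length at most $2n$. Resolving along both paths, and then on $x$, gives a tree-like refutation of size $O(n)$ and width at most two.
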